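\documentclass[12pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sz}{\operatorname{Sz}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Soc}{\operatorname{Soc}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\title{The Zassenhaus Conjecture for the Suzuki groups and the small Ree groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract:} We prove the First Zassenhaus Conjecture for all simple Suzuki groups $G=\Sz(q)$: every torsion unit of augmentation 1 in $\Z G$ is conjugate in $\Q G$ to an element of $G$. The proof combines an induction over Brauer characters in defining characteristic with a decomposition of the double action module. We also show that the conjecture fails for every simple Ree group ${}^2G_2(q)$.\\

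For a finite group $G$ let $V(\Z G)$ be the group of units of augmentation 1 in $\Z G$. Two elements or subgroups of $V(\Z G)$ are called rationally conjugate if they are conjugate by a unit of $\Q G$. The First Zassenhaus Conjecture \cite{Zas} asserts that every torsion element of $V(\Z G)$ is rationally conjugate to an element of $G$. It holds for nilpotent groups \cite{Wei91} and for cyclic-by-abelian groups \cite{CMdR}, but F.~Eisele and L.~Margolis found metabelian counterexamples \cite{EM18}. It remains to decide for which groups it is true, see the survey \cite{MdR}.

The non-abelian simple groups for which it has been verified in the literature are all of the form $\PSL(2,q)$. They are the groups with $q\leq 32$, with $q$ a Fermat or Mersenne prime \cite{MdRS}, and with $q$ a prime or the square of a prime such that $(q-1)/4$ or $(q+1)/4$ is prime, see \cite{EM22}. For the Suzuki groups there are results on automorphisms of $\Z G$ \cite{Ble} and on certain torsion subgroups \cite{BK}. Moreover, if a prime $r$ divides $|G|$ only once, the theory of blocks of defect 1 settles the units of order $r$ \cite{EM22} and the existence of units of order $rs$ for primes $s$ \cite{CM}. We decide the conjecture for two complete series of simple groups.\\

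{\bf Theorem 1:} Let $G=\Sz(q)$ with $q=2^{2m+1}\geq 8$. Then every torsion unit in $V(\Z G)$ is rationally conjugate to an element of $G$.\\

{\bf Theorem 2:} For the same groups $G$, every finite subgroup of odd order in $V(\Z G)$ is rationally conjugate to a subgroup of $G$.\\

{\bf Theorem 3:} Let $G={}^2G_2(q)$ with $q=3^{2m+1}\geq 27$. Then $V(\Z G)$ contains a unit of order 6 which is not rationally conjugate to an element of $G$.\\

The starting point for Theorem 1 is the idea behind Margolis' Sylow theorem for $\PSL(2,q)$ \cite{Mar}. One runs through a sequence of representations in defining characteristic, each of which has only few new eigenvalues, and uses at each step that eigenvalue multiplicities are non-negative integers. Margolis, del R\'io and Serrano \cite{MdRS} rephrased this induction in terms of sums of roots of unity and added a divisibility argument, and we use both. For $\Sz(q)$ the weights form a lattice of rank two. We identify it with $\Z[i]$ or $\Z[\sqrt2]$ and let the induction run over the length of a weight.

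\section{Methods and known results}

Let $G$ be a finite group. For $u=\sum a_gg$ in a group ring of $G$ and $x\in G$, the {\bf partial augmentation} $\eps_x(u)$ is the sum of the $a_g$ over the conjugacy class $x^G$.

\begin{lemma}[{\cite[Th. 2.5]{MRSW}}]\label{MRSW}
A unit $u\in V(\Z G)$ of order $n$ is rationally conjugate to an element of $G$ if and only if $\eps_x(u^d)\geq0$ for all $x\in G$ and all $d\mid n$.
\end{lemma}

Let $u\in V(\Z G)$ have order $n>1$. We freely use that $\eps_1(u)=0$ (Berman--Higman), that $\eps_x(u)=0$ unless $x^n=1$ \cite{Her07}, and that $n$ divides the exponent of $G$ \cite{CL}.

Let $\Psi$ be a representation of $G$ in a prime characteristic not dividing $n$, with Brauer character $\psi$. We lift the eigenvalues of $\Psi(u)$ to complex roots of unity and write $\Psi(u)\sim(\xi_1,\xi_2,\dots)$ for their list. By \cite{Her07} their sum is $\psi(u)=\sum_{x^G}\eps_x(u)\psi(x)$. If $\zeta$ is a primitive $n$-th root of unity, the multiplicity of $\xi\in\langle\zeta\rangle$ in the list is
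\begin{equation}\label{HeLP}
\mu(\xi,u,\psi)=\frac1n\sum_{d\mid n}\Tr_{\Q(\zeta^d)/\Q}\bigl(\psi(u^d)\xi^{-d}\bigr).
\end{equation}
This formula underlies the HeLP-method \cite{LP}, \cite{Her07}. We will combine it with the following fact.

\begin{lemma}[{\cite[Prop. 3.2]{MdRS}}]\label{div}
Let $P\in\Z[X]$ and $d\mid n$. If $P(\zeta^{d'})=0$ for all divisors $d'\neq d$ of $d$, then $P(\zeta^d)\in d\,\Z[\zeta]$.
\end{lemma}

Let $\ell$ be a prime, $\Z_\ell$ the ring of $\ell$-adic integers and $C$ a finite group of units of $\Z_\ell G$. The {\bf double action module} is the $\Z_\ell[G\times C]$-lattice $M=\Z_\ell G$ with $(x,v)\cdot a=vax^{-1}$. Its character is $\chi_M(x,v)=|C_G(x)|\,\eps_x(v)$, see \cite[Section 2]{MdR}. Fixed points are denoted by superscripts.

\begin{lemma}[{\cite[Th. 2]{Wei88}}]\label{Weiss}
Let $P$ be a normal subgroup of a finite $\ell$-group $\Gamma$ and let $L$ be a $\Z_\ell\Gamma$-lattice. If $L$ is free over $\Z_\ell P$ and $L^P$ is a permutation lattice for $\Gamma/P$, then $L$ is a permutation lattice.
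\end{lemma}

We recall the structure of $G=\Sz(q)\leq\operatorname{GL}(4,q)$ from \cite{Suz} and \cite[XI.3]{HB}. Put $\theta=2^{m+1}$, so that $\theta^2=2q$. The group $G$ has a Sylow 2-subgroup of exponent 4 and cyclic Hall subgroups $A_0$, $A_+$, $A_-$ of the pairwise coprime orders $q-1$, $q+\theta+1$, $q-\theta+1$. The conjugates of these four subgroups form a partition of $G$, and the centralizer of an element of prime order is the member of the partition containing it. All involutions are conjugate. The conjugates of $g\in A_0$ in $A_0$ are $g^{\pm1}$, and those of $g\in A_\pm$ in $A_\pm$ are $g^{\pm1},g^{\pm q}$. In the natural representation $\Theta$ an element of $A_0$ has eigenvalues of the form $\xi^{\pm1},\xi^{\pm(1+\theta)}$.\\

{\bf Notation:} Let $n>1$ divide one of $|A_0|$, $|A_+|$, $|A_-|$. We speak of the {\it split case} if $n\mid q-1$ and of the {\it non-split case} otherwise. Every prime divisor $r$ of $n$ is at least 5. In the split case 2 has odd order modulo $r$, so
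\begin{equation}\label{primes}
r\in\{7,23\}\quad\text{or}\quad r\geq31.
\end{equation}
Put $\sigma=1+\sqrt2$ in the split case and $\sigma=i$ in the non-split case, and let $\Lambda=\Z[\sigma]$. This is a principal ideal domain. There is a ring epimorphism $\pi:\Lambda\to\Z/n$ sending $\sigma$ to $1+\theta$ or to $q$, respectively. We usually omit $\pi$, in particular in exponents. Let $\bar\nu$ be the algebraic conjugate of $\nu=a+b\sigma$. The norm $\N(\nu)=\nu\bar\nu$ equals $a^2+2ab-b^2$ or $a^2+b^2$, respectively. The {\it length} of $\nu$ is $\|\nu\|=\sqrt{a^2+b^2}$. In both cases $|\N(\nu)|\leq\sqrt2\,\|\nu\|^2$.

Let $W$ be the group of the eight signed permutations of the coordinates $a,b$. Let $W_0\leq W$ consist of the multiplications by $\pm1$ in the split case and by $\pm1,\pm\sigma$ in the non-split case. If $g\in G$ has order $n$, then $x\mapsto g^x$ induces a bijection from the $W_0$-orbits on $\Z/n$ to the classes of elements of order dividing $n$. All orbits except $\{0\}$ have size $|W_0|$.

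\begin{lemma}\label{reps}
Let $g\in\Sz(q)$ have order $n$. Then $\Theta(g)\sim(\zeta,\zeta^{-1},\zeta^\sigma,\zeta^{-\sigma})$ for a primitive $n$-th root of unity $\zeta$. For each $\lambda=a+b\sigma$ with $a\geq b\geq0$ there are a 2-modular representation $\Theta_\lambda$ and a $W$-invariant function $m_\lambda:\Lambda\to\mathbb{N}_0$ such that the eigenvalues of $\Theta_\lambda(g)$ are the $\zeta^\nu$, each $\nu$ being counted $m_\lambda(\nu)$ times.

Call $\nu$ a weight if $m_\lambda(\nu)>0$. Then $m_\lambda(\lambda)=1$, all weights outside $W\lambda$ are shorter than $\lambda$, and $0$ is not a weight if $\N(\lambda)$ is odd.
\end{lemma}

{\it Proof:} In the non-split case the first claim holds because the eigenvalues are permuted by taking $q$-th powers and $q^2\equiv-1 \pmod n$. Let $\Theta'$ be the twist of $\Theta$ by the field automorphism $x\mapsto x^\theta$. In both cases $\{\pm\theta,\pm\theta\sigma\}=\{\pm1\pm\sigma\}$ in $\Z/n$. Put $\Theta_\lambda=\Theta^{\otimes(a-b)}\otimes\Theta'^{\otimes b}$. Let $m_\lambda(\nu)$ be the number of ways to write $\nu$ as an ordered sum of $a-b$ elements of $\{\pm1,\pm\sigma\}$ followed by $b$ elements of $\{\pm1\pm\sigma\}$. Clearly $m_\lambda(\lambda)=1$. A weight $x+y\sigma$ satisfies $|x|,|y|\leq a$ and $|x|+|y|\leq a+b$, so it lies in the convex hull of $W\lambda$. Finally $x+y\equiv a+b\equiv\N(\lambda)\pmod 2$. \hfill$\Box$\\

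The Brauer character of $\Theta_\lambda$ is denoted by $\psi_\lambda$. Note that $\Theta_1=\Theta$.\\

For the simple group $G={}^2G_2(q)$ we need the following results of H.~N.~Ward \cite{War}.
\begin{enumerate}
\item[(R1)] A Sylow 2-subgroup $E$ is elementary abelian of order 8, and $N_G(E)=E\rtimes F$ with $F$ non-abelian of order 21 and faithful on $E$. Fix $T\in F$ of order 3 and let $J$ be the involution in $E$ commuting with $T$. Then $|C_G(T)|=2q^2$, and $T$ is not conjugate to $T^{-1}$ in $G$.
\item[(R2)] $T$ lies in a Sylow 3-subgroup $Q$ normalized by $J$. The centre $Z$ of $Q$ has order $q$ and is inverted by $J$, and its non-trivial elements are conjugate in $G$. The derived group $Q'\geq Z$ is elementary abelian of order $q^2$. We have $T\in Q'\setminus Z$, and $x^Q=xZ$ for all $x\in Q'\setminus Z$.
\item[(R3)] Exactly four classes of elements of odd order are not real. There is a pair of non-real, complex conjugate irreducible characters of degree $3^m(q^2-1)$, hence of 2-defect zero.
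\end{enumerate}

\section{Proofs of the theorems}

We begin with the arithmetic of $\Lambda$. For $\nu=a+b\sigma$ put $\Delta(\nu)=ab(a^2-b^2)$ and $\nu^*=a-b\sigma$. In the non-split case $W\nu=W_0\nu\cup W_0\bar\nu$. In the split case $\sigma\bar\nu=-b+a\sigma$, so
\begin{equation}\label{orbit}
W\nu=\{\pm\nu,\ \pm\sigma\bar\nu\}\cup\{\pm\nu^*,\ \pm\sigma\overline{\nu^*}\},
\end{equation}
and $\Delta$ takes the value $\Delta(\nu)$ on the first set and $-\Delta(\nu)$ on the second. For $d\mid n$ let $I_d=\pi^{-1}(d\Z/n\Z)$, an ideal of index $d$ in $\Lambda$.

\begin{prop}\label{arith}
\begin{enumerate}
\item[(i)] In the split case, if $\Delta(\nu)<0$, then $\sigma\nu$ or $\sigma^{-1}\nu$ is shorter than $\nu$.
\item[(ii)] If $\nu$ generates $I_d$, then $\bar\nu$ is a unit modulo $n$.
\item[(iii)] A shortest generator $\nu$ of $I_d$ satisfies $d/\sqrt2\leq\|\nu\|^2\leq d$. In the split case $\Delta(\nu)>0$ if $d>1$. Every non-zero $\kappa\in I_d$ with $\|\kappa\|^2\leq d$ generates $I_d$.
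\end{enumerate}
\end{prop}

{\it Proof of Proposition \ref{arith}:} (i) We have $\|\sigma\nu\|^2-\|\nu\|^2=4b(a+b)$ and $\|\sigma^{-1}\nu\|^2-\|\nu\|^2=4a(a-b)$. The product of these numbers is $16\Delta(\nu)$.

(ii) Suppose $\bar\nu\in I_r$ for a prime $r\mid n$. Then $r$ divides $\N(\nu)=\pm d$, so $\nu\in I_r$ as well. Now $\nu-\bar\nu=b(\sigma-\bar\sigma)$ and $\sigma-\bar\sigma$ is a unit modulo $n$. Hence $r$ divides $b$, and then also $a$. So $I_d\subseteq r\Lambda$, which is impossible as $\Lambda/I_d$ is cyclic.

(iii) The lower bound follows from $|\N(\nu)|=d$. The last claim holds since a non-zero element of $I_d$ which is not a generator has norm at least $2d$ in absolute value. In the non-split case $\|\nu\|^2=d$. In the split case $\Delta(\nu)\geq0$ by (i), so $d^2=\N(\nu)^2=\|\nu\|^4+4\Delta(\nu)\geq\|\nu\|^4$. If $\Delta(\nu)=0$, then $\nu$ is an integer multiple of one of $1,\sigma,1\pm\sigma$, which are units modulo $n$. By (ii) the integer is prime to $n$, so $d=1$. \hfill$\Box$\\

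The next result deals with units of even order and provides the base of our induction. Its proof adapts to the double action module the idea of J.~F.~Carlson \cite{Car} of decomposing a module by means of cohomology classes. For the standard facts on cohomology and projective modules we refer to \cite{Ben}.

\begin{prop}\label{local}
Let $G=\Sz(q)$, let $u\in V(\Z G)$ have order $n$ and let $\ell$ be a prime dividing $n$.
\begin{enumerate}
\item[(i)] For every $h\in G$ with $h^\ell=1$ we have
$$\sum_{x^G:\ x^{n/\ell}\in h^G}\eps_x(u)=\eps_h(u^{n/\ell})\in\{0,1\}.$$
\item[(ii)] If $n$ is a power of $\ell$, then $\eps_x(u)=1$ for one class of elements $x$ of order $n$, and $\eps_x(u)=0$ for all other such classes.
\end{enumerate}
\end{prop}

{\it Proof of Proposition \ref{local}:} Let $C=\langle u\rangle$, $z=u^{n/\ell}$, and let $M=\Z_\ell G$ be the double action module. For $h\in G$ with $h^\ell=1$ put $Z_h=\langle(h,z)\rangle$. These are the subgroups of order $\ell$ of $G\times C$ not contained in $G$. Fix such an $h$ and a subgroup $H\leq G$ containing it.

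Consider the Tate cohomology ring $\mathcal{E}^*=\hat H^*(H\times C,\End_{\Z_\ell}(M))$. The ring $\mathcal{E}^0$ is finite. It is the quotient of $\End_{H\times C}(M)$ by the maps factoring through a projective lattice. Classes of even degree in $H^*(H\times C,\Z)$ map to central elements of $\mathcal{E}^*$. We claim:
\begin{itemize}
\item[$(*)$] There is a central idempotent $e\in\mathcal{E}^0$ such that, for $h'\in H$ with $h'^\ell=1$, the restriction of $e$ to $Z_{h'}$ is $1$ if $h'\in h^H$ and $0$ otherwise.
\end{itemize}
The exact sequence $0\to\Z\to\Z C\to\Z C\to\Z\to0$ represents a generator $t$ of $H^2(C,\Z)$. Since $M$ is free over $\Z_\ell H$, the lattice $M\otimes\Z C$ is projective for $H\times C$. Tensoring the sequence with $M$ therefore shows that $t$ is invertible in $\mathcal{E}^*$.

The class $t$ is the first Chern class of a faithful linear character of $C$. Let $\omega$ be the value of this character at $z$. Let $\rho$ be a complex representation of $H$, with Chern classes $c_i(\rho)\in H^{2i}(H,\Z)$, and let $\omega^{a_1},\omega^{a_2},\dots$ be the eigenvalues of $\rho(h')$. By the Whitney formula the central element $c_i(\rho)t^{-i}$ of $\mathcal{E}^0$ restricts on $Z_{h'}$ to a scalar in $\mathbb{F}_\ell$, namely the $i$-th elementary symmetric function of the $a_j$. These scalars depend only on the $H$-class of $h'$. They also determine this class, since they determine the eigenvalues of every $\rho(h')$. By interpolation, some integer polynomial in the $c_i(\rho)t^{-i}$ has the restrictions required in $(*)$. A suitable power of it is idempotent, and $(*)$ follows.

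Lift any $e$ as in $(*)$ to an idempotent of $\End_{H\times C}(M)$, again called $e$, and put $L=eM$. Then $L$ is projective for $Z_{h'}$ if $h'\notin h^H$, while $(1-e)M$ is projective for $Z_{h'}$ if $h'\in h^H$. Both are projective for $H$.

Let $v\in\{u,z\}$ have order $n_v$ and let $x\in H$. A lattice which is projective for the subgroup of order $\ell$ of the cyclic group $\langle(x,v)\rangle$ is projective for the whole cyclic group, so its character vanishes at $(x,v)$. Thus $\chi_L(x,v)$ is always $0$ or $\chi_M(x,v)$. If $x^{n_v}\neq1$, then $\chi_M(x,v)=0$. Otherwise the subgroup of order $\ell$ is $Z_{h'}$ with $h'=x^{n_v/\ell}$. Hence
\begin{equation}\label{charL}
\chi_L(x,v)=\begin{cases}|C_G(x)|\,\eps_x(v),& x^{n_v/\ell}\in h^H,\\ 0,&\text{otherwise.}\end{cases}
\end{equation}

(i) Take $H=G$. Averaging \eqref{charL} over $x$ shows that the two sides of the asserted equation are the traces of $u$ and $z$ on $L^G$. This lattice is a direct summand of $M^G\cong\Z_\ell$, on which $C$ acts trivially. So both traces equal the rank of $L^G$, which is 0 or 1.

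(ii) By (i) for $h=1$, the partial augmentations of $u$ at elements of order less than $n$ sum to 0. So it suffices to show $\eps_x(u)\geq0$ for $x$ of order $n$. Take $h=x^{n/\ell}$ and $H=C_G(h)$. Then $H=P\times K$ with $P$ an $\ell$-group and $|K|$ prime to $\ell$, and $H\cap yHy^{-1}=1$ for $y$ outside $B=N_G(H)$.

The group $B/H$ acts on $\mathcal{E}^0$ by conjugation. For $y\in B\setminus H$ we have $y^{-1}hy\notin h^H=\{h\}$, so ${}^ye$ restricts to 0 on $Z_h$. Before lifting $e$ we may therefore replace it by $e\prod_{1\neq y\in B/H}(1-{}^ye)$. Then $(*)$ still holds, and $e\cdot{}^ye=0$ in $\mathcal{E}^0$ for all $y\in B\setminus H$.

The $\Z_\ell C$-endomorphism $a\mapsto e\sum_{y\in G/H}y\cdot a$ of $L^H$ factors through $M^G$. Split the sum according to the double cosets $HyH$.
\begin{itemize}
\item The coset $H$ contributes the identity.
\item For $y\in B\setminus H$ the contribution is $a\mapsto(e\cdot{}^ye)(y\cdot a)$. It factors through the $H$-fixed points of a projective $\Z_\ell[H\times C]$-lattice, which are projective for $C$.
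\item For $y\notin B$ the contribution is $a\mapsto\sum_{w\in H}w\cdot e(y\cdot a)$. It factors through $L$, which is projective for $Z_1$ and hence for $C$.
\end{itemize}
So $L^H$ is a direct summand of the sum of $\Z_\ell$ and a free $\Z_\ell C$-lattice. By the Krull--Schmidt theorem it is a permutation lattice. By Lemma \ref{Weiss}, $L^K$ is a permutation lattice for $P\times C$. Now \eqref{charL} gives
$$0\leq\chi_{L^K}(x,u)=\frac1{|K|}\sum_{k\in K}\chi_L(xk,u)=\frac{|C_G(x)|}{|K|}\,\eps_x(u).$$
This proves the proposition. \hfill$\Box$\\

{\it Proof of Theorem 1:} Let $u\in V(\Z G)$ have order $n>1$. If $n$ is prime, the claim follows from Proposition \ref{local}(i) and Lemma \ref{MRSW}. If $n=4$, it follows from Proposition \ref{local}(ii), because there is only one class of involutions. If $n=rs$ with distinct primes $r,s$, then by Proposition \ref{local}(i) for $h=1$ the partial augmentations at elements of order $r$ sum to 0, and so do those at elements of order $s$. So $G$ has an element of order $rs$. Applying this to the powers of an arbitrary $u$, we see that $n$ divides one of $4$, $|A_0|$, $|A_+|$, $|A_-|$.

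We may thus assume that $n$ is odd and composite and, by induction, that $u^d$ is rationally conjugate to an element of $G$ for all $1<d\mid n$. There are three steps.
\begin{enumerate}
\item[a)] We find $g\in G$ of order $n$ such that $\Theta(u)$ and $\Theta(g)$ have the same eigenvalues.
\item[b)] We encode the difference of the partial augmentations of $u$ and $g$ in a function $\delta$ on $\Lambda$, and show that $\delta(1)=0$ implies $\delta=0$.
\item[c)] We show $\delta(1)=0$.
\end{enumerate}

{\it Step a).} The powers of $u$ of prime order act non-trivially in $\Theta$, so $\Theta(u)$ has order $n$. Every list $(\zeta^{\pm1},\zeta^{\pm\sigma})$ with $\zeta$ a primitive $n$-th root of unity belongs to some element of order $n$ in $G$. In the non-split case the eigenvalues of $\Theta(u)\in\operatorname{GL}(4,q)$ are permuted by taking $q$-th powers, so they form such a list.

Consider the split case. Elements of odd order in $G$ are real, so $\Theta(u)\sim(\xi_1^{\pm1},\xi_2^{\pm1})$. Looking at the powers of $u$ of prime order we see that $\xi_1$ and $\xi_2$ have order $n$. So
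$$\Theta(u)\sim(\zeta,\zeta^{-1},\zeta^\tau,\zeta^{-\tau})$$
with $\zeta$ of order $n$ and $\tau\in(\Z/n)^\times$. Let $\Sigma=\{\pm\sigma,\pm\sigma^{-1}\}$. We have to show $\tau\in\Sigma$ modulo $n$, and by induction this holds modulo every proper divisor of $n$. The four elements of $\Sigma$ are distinct modulo each prime divisor of $n$, since $\sigma-\sigma^{-1}=2$ and $\sigma+\sigma^{-1}=2\sqrt2$. So we are done if all prime powers dividing $n$ and all products of two distinct prime divisors of $n$ are proper divisors. Two cases remain.

First let $n$ be a power of a prime $r$. By Proposition \ref{local}(ii) there is a $g$ of order $n$ with $\psi_1(u)-\psi_1(g)\in\Q(\zeta^r)$. Both terms are sums of four primitive $n$-th roots of unity, and these have trace 0 over $\Q(\zeta^r)$. So $\psi_1(u)=\psi_1(g)$. In a vanishing integer combination of $n$-th roots of unity the coefficients are constant on the cosets of the group of $r$-th roots of unity. As $r>4$, the two lists of eigenvalues coincide.

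Now let $n=rs$ with primes $r<s$, and suppose $\tau\notin\Sigma$. After reordering the eigenvalues we may assume $\tau\equiv\sigma\pmod s$. Choose $g$ with $\Theta(g)\sim(\zeta^{\pm1},\zeta^{\pm\sigma})$ and write $\eps(l)=\eps_{g^l}(u)$. By Proposition \ref{local}(i) we have $\psi_\lambda(u^d)=\sum_{x^G}\eps_x(u)\psi_\lambda(x^d)$ for all $d\mid n$. So for $l\in(\Z/n)^\times$ formula \eqref{HeLP} gives
$$\mu(\zeta^l,u,\psi_\lambda)=\sum_{x^G}\eps_x(u)\,\mu(\zeta^l,x,\psi_\lambda)=\frac12\sum_\nu m_\lambda(\nu)\,\eps(l/\nu),$$
where $\nu$ runs through the weights which are units modulo $n$. For $\lambda=1$ this says that $w(l)=\eps(l)+\eps(l/\sigma)$ is the characteristic function of $\{\pm1,\pm\tau\}$ on $(\Z/n)^\times$.

The weights of $\Theta_{2+\sigma}$ are $\pm1,\pm\sigma$, each twice, and $\pm\sigma^{-1},\pm\sigma^2,\pm\beta,\pm\gamma$, where
$$\beta=3+\sqrt2,\qquad\gamma=1+2\sqrt2.$$
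These two elements have norm $\pm7$. If $7\mid n$, then $\theta\equiv4\pmod 7$. So $\gamma$ is always a unit modulo $n$, and $\beta$ is one unless $r=7$. If $r=7$, all terms containing $\beta$ are to be omitted below. With $R(l)=\eps(l/\gamma)+\eps(l/\beta)$ we obtain
\begin{equation}\label{sixteen}
0\leq\mu(\zeta^l,u,\psi_{2+\sigma})=w(\sigma l)+w(l)+w(l/\sigma)+R(l).
\end{equation}
Put $v(l)=R(l)+R(l/\sigma)=w(l/\gamma)+w(l/\beta)$. Since $v(\gamma)\geq1$ and $w(\sigma^{\pm1})=0$,
$$R(\sigma\gamma)+R(\sigma^{-2}\gamma)=v(\sigma\gamma)-v(\gamma)+v(\sigma^{-1}\gamma)\leq w(\sigma\gamma/\beta)+w(\sigma^{-1}\gamma/\beta)-1.$$
So either $r\neq7$ and one of $w(\sigma^{\pm1}\gamma/\beta)$ is non-zero, or $R$ is negative at $\sigma\gamma$ or at $\sigma^{-2}\gamma$. In the latter case \eqref{sixteen} shows $w(\sigma^j\gamma)\neq0$ for some $-3\leq j\leq2$. Reducing modulo $s$, we arrive at one of the following:
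\begin{itemize}
\item $r\neq7$, and $s$ divides $\N(\sigma^j\gamma\pm\beta)$ for some sign and some $-2\leq j\leq1$;
\item $s$ divides $\N(\sigma^j\gamma\pm1)$ for some sign and some $-4\leq j\leq2$.
\end{itemize}
These norms are listed below, where $(x,y)$ stands for $x+y\sqrt2$.
$$\begin{array}{c|ccccccc}
j&-4&-3&-2&-1&0&1&2\\\hline
\sigma^j\gamma&(-31,22)&(13,-9)&(-5,4)&(3,-1)&(1,2)&(5,3)&(11,8)\\
\N(\sigma^j\gamma+1)&-68&34&-16&14&-4&18&16\\
\N(\sigma^j\gamma-1)&56&-18&4&2&-8&-2&-28\\
\N(\sigma^j\gamma+\beta)&&&-46&36&-2&32&\\
\N(\sigma^j\gamma-\beta)&&&46&-8&2&-4&
\end{array}$$
By \eqref{primes} we have $s\geq23$, and $s\geq31$ if $r\neq7$. So neither alternative occurs, and step a) is complete.\\

{\it Step b).} Fix $g$ as in a) and $\zeta$ as in Lemma \ref{reps}, and write $\Tr=\Tr_{\Q(\zeta)/\Q}$. The eigenvalues of $\Theta(g^x)$ determine the class of $g^x$. In the split case this holds because $\sigma\pm1$ and $\sigma^2\pm1$ are units modulo $n$. Hence $u^d$ is rationally conjugate to $g^d$ for all $1<d\mid n$. For $\nu\in\Lambda$ define
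$$\delta(\nu)=\sum_{x\in\Z/n}\bigl(\eps_{g^x}(u)-\eps_{g^x}(g)\bigr)\zeta^{x\nu}.$$
By Fourier inversion and Lemma \ref{MRSW}, the theorem follows once we know $\delta=0$.

The function $\delta$ is $W_0$-invariant, and $\delta(\nu)=0$ if $\pi(\nu)=0$. If $\pi(\nu)$ has prime additive order $\ell$, then $\sum_{w\in W_0}\zeta^{wx\nu}$ depends only on the class of $(g^x)^{n/\ell}$. So Proposition \ref{local}(i) yields
\begin{equation}\label{primeorder}
\delta(\nu)=0\quad\text{if the additive order of $\pi(\nu)$ is 1 or a prime.}
\end{equation}
Moreover
\begin{equation}\label{diff}
\psi_\lambda(u)-\psi_\lambda(g)=\frac1{|W_0|}\sum_\nu m_\lambda(\nu)\delta(\nu).
\end{equation}
For $l\in\Z/n$ consider the integer $f_\lambda(l)=\mu(\zeta^l,u,\psi_\lambda)-\mu(\zeta^l,g,\psi_\lambda)$. By \eqref{HeLP},
\begin{equation}\label{f}
f_\lambda(l)=\frac1n\Tr\bigl((\psi_\lambda(u)-\psi_\lambda(g))\zeta^{-l}\bigr)\quad\text{and}\quad f_\lambda(l)\geq-\sum_{\pi(\nu)=l}m_\lambda(\nu).
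\end{equation}
For use in step c) we prove a little more than announced.\\

{\bf Claim:} Let $D=\delta$, or let the case be split and $D(\nu)=\delta(\nu)+\delta(\sigma\nu)$. If $D(1)=0$, then $D=0$.\\

We have $D(\nu)=P(\zeta^\nu)$ for a fixed $P\in\Z[X]$. So whether $D(\nu)$ vanishes depends only on $\gcd(\pi(\nu),n)$. Suppose that $\nu$ has minimal length with $D(\nu)\neq0$, and put $d=\gcd(\pi(\nu),n)$ and $k=n/d$. Then $d>1$, and $k$ is composite by \eqref{primeorder}. As $D$ is non-zero on all generators of $I_d$, Proposition \ref{arith}(iii) shows that $\nu$ is a shortest generator of $I_d$. A divisor $d'\neq d$ of $d$ satisfies $d'<d/\sqrt2$, so $I_{d'}$ has a generator shorter than $\nu$, and $D(d')=0$. By Lemma \ref{div},
$$D(\nu)=d\alpha\quad\text{with}\quad0\neq\alpha\in\Z[\xi],$$
where $\xi=\zeta^\nu$ is a primitive $k$-th root of unity.

Let $\lambda=a+b\sigma$ be the element of $W\nu$ with $a\geq b\geq0$. Then $D$ vanishes on all weights of $\Theta_\lambda$ outside $W_0\nu$. Indeed, it vanishes on shorter weights by the choice of $\nu$, and on the associates of $\bar\nu$ by Proposition \ref{arith}(ii). In the split case the remaining elements of \eqref{orbit} have shorter associates, by Proposition \ref{arith}(iii) and (i). Hence $\sum_\kappa m_\lambda(\kappa)D(\kappa)=|W_0|\,D(\nu)$.

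It also follows that the elements of $W_0\nu$ are the only weights in $I_d$. For $0$ is not a weight, as $\N(\lambda)$ is odd, and any other weight in $I_d$ generates $I_d$ by Proposition \ref{arith}(iii), so that $D$ does not vanish on it.

For $j\in\Z/k$ let $F(j)=f_\lambda(j\nu)$ if $D=\delta$, and $F(j)=f_\lambda(j\nu)+f_\lambda(j\nu/\sigma)$ otherwise. By \eqref{diff} and \eqref{f},
$$F(j)=\frac1n\Tr\bigl(D(\nu)\xi^{-j}\bigr)=\frac ck\Tr_{\Q(\xi)/\Q}(\alpha\xi^{-j}),\qquad c=\frac{\varphi(n)}{\varphi(k)}\geq\varphi(d)\geq4,$$
with $\varphi$ Euler's function. In particular $F$ sums to zero over every coset of a non-trivial subgroup of $\Z/k$. The conjugates $\alpha'$ of $\alpha$ under $\operatorname{Gal}(\Q(\xi)/\Q)$ multiply to a non-zero integer. So Parseval's identity and the inequality of the arithmetic and geometric means give
\begin{equation}\label{Parseval}
\sum_jF(j)^2=\frac{c^2}k\sum_{\alpha'}|\alpha'|^2\geq16\,\frac{\varphi(k)}k.
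\end{equation}

On the other hand, by \eqref{f} the integer $F(j)$ can be negative only for $j\in\{\pm1,\pm\sigma\}$, and then it equals $-1$. The difference of two distinct such $j$ generates $\Z/k$. As $k$ is composite, a coset of a subgroup of prime order contains at most one of them. Therefore $F$ takes only the values $0,\pm1$, and $\sum_jF(j)^2\leq8$.

Suppose that $k$ has two distinct prime divisors $r$ and $s$. Choose $j$ with $F(j)<0$, then $y$ of order $r$ with $F(j+y)>0$, and then $y'$ of order $s$ with $F(j+y+y')<0$. The element $y+y'$ has order $rs$ and generates $\Z/k$, so $k=rs$. Thus $k$ has at most two prime divisors, and \eqref{Parseval} gives $\sum_jF(j)^2\geq16\cdot\frac45\cdot\frac67>8$. This contradiction proves the Claim.\\

{\it Step c).} By step a) and \eqref{diff} for $\lambda=1$ we have $\delta(1)+\delta(\sigma)=0$. In the non-split case $\delta(\sigma)=\delta(1)$, and we are done. In the split case the second version of the Claim gives
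\begin{equation}\label{anti}
\delta(\sigma\nu)=-\delta(\nu)\quad\text{for all }\nu\in\Lambda.
\end{equation}
If $n$ is a power of 7, then $(\Z/n)^\times/\{\pm1\}$ has odd order. So $\sigma^j\equiv\pm1$ for some odd $j$, and \eqref{anti} gives $\delta(1)=0$. By \eqref{primes} we may now assume that $n$ has a prime divisor $s\geq23$.

We show that $f_\lambda=0$ if $\|\lambda\|^2\leq n/s$. By \eqref{diff}, \eqref{f} and \eqref{anti} we have $f_\lambda(\sigma l)=-f_\lambda(l)$. So if $f_\lambda\neq0$, there is an $l\neq0$ with $f_\lambda(\sigma^{2j}l)<0$ for all $j\geq0$. By \eqref{f} there are weights $\nu_j$ of $\Theta_\lambda$ with $\pi(\nu_j)=\sigma^{2j}l$. Then $n$ divides $\N(\nu_{j+1}-\sigma^2\nu_j)$. In the basis $1,\sigma$, the quadratic form $\N$ and multiplication by $\sigma$ have the symmetric matrices $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\1&2\end{smallmatrix}\right)$, of operator norms $\sqrt2$ and $1+\sqrt2$. Expanding the form and using $\N(\sigma^2\nu_j)=\N(\nu_j)$ we get
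$$|\N(\nu_{j+1}-\sigma^2\nu_j)|\leq\bigl(2\sqrt2+2\sqrt2\,(1+\sqrt2)^2\bigr)\frac ns<\frac{20n}s<n.$$
So $\nu_{j+1}=\sigma^2\nu_j$ for all $j$. As $\nu_0\neq0$, this gives infinitely many weights, a contradiction.

Thus \eqref{diff} vanishes for $\|\lambda\|^2\leq n/s$. By Lemma \ref{reps} and induction on the length, $\sum_{w\in W}\delta(w\nu)=0$ for $\|\nu\|^2\leq n/s$. Put $\eta(\nu)=\delta(\nu)+\delta(\sigma\bar\nu)$. By \eqref{orbit},
$$\eta(\nu)+\eta(\nu^*)=0\quad\text{for }\|\nu\|^2\leq n/s,$$
and by \eqref{anti} we have $\eta(\sigma\nu)=-\eta(\nu)$ for all $\nu$. Another induction on the length shows $\eta(\nu)=0$ for $\|\nu\|^2\leq n/s$. If $\Delta(\nu)<0$, this follows from Proposition \ref{arith}(i). If $\Delta(\nu)>0$, the same argument applies to $\nu^*$. If $\Delta(\nu)=0$, then $\nu^*\in\{\pm\nu,\pm\sigma\bar\nu\}$, so $\eta(\nu^*)=\eta(\nu)$ and both vanish.

Finally let $\nu$ be a shortest generator of $I_{n/s}$. Then $\eta(\nu)=0$ by Proposition \ref{arith}(iii) and $\delta(\nu)=0$ by \eqref{primeorder}, so $\delta(\sigma\bar\nu)=0$. By Proposition \ref{arith}(ii) this number is a Galois conjugate of $\delta(1)$. So $\delta(1)=0$, and Theorem 1 is proved. \hfill$\Box$\\

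{\it Proof of Theorem 2:} Let $U\leq V(\Z G)$ have odd order and let $R$ be a Sylow $r$-subgroup of $U$. The Sylow $r$-subgroups of $G$ are cyclic, so $R=\langle v\rangle$ is cyclic by \cite{Her08}. By Theorem 1, $v$ is rationally conjugate to some $g\in G$. If $v$ is conjugate to $v^j$ in $U$, then $g$ is conjugate to $g^j$ in $G$, so $j^4\equiv1\pmod{|R|}$. As $|U|$ is odd, $N_U(R)=C_U(R)$. By Burnside's theorem $U$ has a normal $r$-complement for every $r$. So $U$ is nilpotent, hence cyclic, and Theorem 1 applies. \hfill$\Box$\\

{\it Proof of Theorem 3:} Let $G={}^2G_2(q)$ and use the notation of (R1)--(R3). We construct $u\in V(\Z G)$ of order 6 with
\begin{equation}\label{target}
\eps_x(u^j)=\eps_x(T^j)+\eps_x\bigl((JT^{-1})^j\bigr)-\eps_x(T^{-j})\quad\text{for all }x\in G,\ j\in\Z.
\end{equation}
Then $\eps_{T^{-1}}(u)=-1$, and the theorem follows from Lemma \ref{MRSW}. As in \cite{CW} and \cite{EM18}, we first find local solutions and then glue them.\\

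{\it A unit over $\mathcal{O}=\Z[\frac12]$.} Let $H=E\rtimes F$. The group $F$ permutes the seven non-trivial characters of $E$ transitively, and $\langle T\rangle$ is the stabilizer of one of them. Hence $\mathcal{O}H\cong\mathcal{O}F\times M_7(\mathcal{O}\langle t\rangle)$ with $t$ of order 3. In the second factor $T$ becomes $\diag(t,tX,tX)$, where $X$ is the permutation matrix of a 3-cycle. The involution $J$ becomes a diagonal matrix with entries $\pm1$ and trace $-1$ which commutes with $T$. So we may assume that it is $\diag(-1,-1_3,1_3)$. Let $Y\in M_2(\Z)$ be the companion matrix of $x^2+x+1$ and put
$$u_0=\bigl(T,\ \diag(-t^{-1},\,-t^{-1}X,\ t,\ t^{-1}Y)\bigr)\in\mathcal{O}H.$$
This is a unit of order 6 and augmentation 1. The irreducible complex representations of $H$ are those of $F$ and the three obtained by specializing $t$ to a cube root of unity. In each of them the eigenvalues of $u_0$ and $T^{-1}$ together are the same as those of $T$ and $JT^{-1}$ together. So $u_0$ satisfies \eqref{target} in $H$, and hence in $G$.\\

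{\it Two estimates.} Let $S$ be a non-trivial simple $G$-module over an algebraically closed field of characteristic 0 or 2. For a cube root of unity $\xi$ let $S_\xi$ be the $\xi$-eigenspace of $T^{-1}$. The $Q$-module $[S,Z]$ is non-zero and has no non-zero $Z$-fixed points. By (R2) its (Brauer) character is constant on $Z\setminus\{1\}$ and on each coset $xZ\neq Z$ in $Q'$, so it vanishes on $Q'\setminus Z$. Hence each of the $q(q-1)$ linear characters of $Q'$ which are non-trivial on $Z$ occurs in $S$. A third of them take the value $\xi$ at $T^{-1}$, and $J$ interchanges these in pairs. Therefore
\begin{equation}\label{rank}
\dim(1+J)S_\xi\geq q(q-1)/6.
\end{equation}

Now let the characteristic be 2, and suppose that the Brauer character $\psi$ of $S$ is not real. By (R3) and Brauer's permutation lemma there are exactly four non-real irreducible Brauer characters, and two of them have defect zero. So the block of $\psi$ contains no non-real irreducible Brauer character outside $\{\psi,\bar\psi\}$. Some ordinary irreducible character $\chi$ of this block is not real on the elements of odd order. On these elements $\chi-\bar\chi$ is then a non-zero integer multiple of $\psi-\bar\psi$. Since $2|\chi(T)|^2\leq|C_G(T)|=2q^2$, we get
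$$\sqrt3\,|\dim S_\xi-\dim S_{\xi^{-1}}|\leq|\psi(T)-\bar\psi(T)|\leq2q.$$
If $\psi$ is real, the left side is 0. As $q\geq27$, comparison with \eqref{rank} gives
\begin{equation}\label{room}
\dim S_\xi-\dim S_{\xi^{-1}}\leq\dim(1+J)S_\xi
\end{equation}
for all simple modules in characteristic 2, including the trivial one.\\

{\it A unit over $\Z_2$.} Let $C=\langle c\rangle=C_3\times C_2$ be cyclic of order 6. For $x\in G$ with $x^6=1$ let $M(x)=\Z_2G$ be the double action module on which $c$ acts as $x$. The lattices $M(T)$ and $M(T^{-1})$ are projective for $G\times C_3$, and $C_2$ acts trivially on them. Write $M(T)\cong P\oplus P_0$ and $M(T^{-1})\cong P'\oplus P_0$, where $P$ and $P'$ have no common non-zero summand.

We claim that the projective $\Z_2[G\times C]$-lattice $P'\otimes\Z_2C_2$ is a direct summand of $M(JT^{-1})$. As projective summands lift, this may be checked over $k=\overline{\mathbb{F}}_2$. For a finite group $\Gamma$ and a $k\Gamma$-module $L$, the projective cover of a simple module occurs as a summand of $L$ as often as the simple module occurs in $\Soc(k\Gamma)L$. Moreover $\Soc(k[G\times C])=\Soc(kG)\otimes\Soc(kC)$, and $\Soc(kG)\cong\bigoplus_SS\otimes S^*$ as a bimodule.

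Consider the simple module $S^*\otimes\xi$, on which $c^4$ acts as $\xi$. By the above, its projective cover occurs $\dim(1+J)S_\xi$ times in $k\otimes M(JT^{-1})$. The same count for $G\times C_3$ gives $\dim S_\xi$ for $M(T^{-1})$ and $\dim S_{\xi^{-1}}$ for $M(T)$. So the multiplicity in $k\otimes P'\otimes\Z_2C_2$ is $\max(0,\dim S_\xi-\dim S_{\xi^{-1}})$, and the claim follows from \eqref{room}.

Write $M(JT^{-1})\cong L\oplus(P'\otimes\Z_2C_2)$, let $\operatorname{sgn}$ be the sign representation of $C_2$, and put
$$M=L\oplus P\oplus(P'\otimes\operatorname{sgn}).$$
Then $\chi_M=\chi_{M(T)}+\chi_{M(JT^{-1})}-\chi_{M(T^{-1})}$. As a $\Z_2G$-lattice $M$ is projective and affords the regular character, so it is free of rank one. Hence $c$ acts on it as left multiplication by a unit $u_2\in\Z_2G$. The double action modules of $u_0$ and $u_2$ over $\Q_2$ have the same character. Therefore $u_2=y^{-1}u_0y$ for some $y\in(\Q_2G)^\times$.\\

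{\it Gluing.} Let $e=\frac16\sum_{j=0}^5u_0^j$. By \eqref{target}, the eigenvalue 1 has the same multiplicity for $u_0$ as for $JT^{-1}$ in every irreducible complex representation. This multiplicity is positive by \eqref{rank}. So $e$ has non-zero image in every simple component of $\Q_2G$. The reduced norm of a central simple algebra over a 2-adic field is surjective. Hence there is a unit $w$ of $e\,\Q_2G\,e$ such that $(w+1-e)y$ has reduced norm 1 in every component. As $w+1-e$ commutes with $u_0$, we may assume that $y$ has reduced norm 1.

The group $G$ has no irreducible character of degree 2, so no component of $\Q G$ is a totally definite quaternion algebra. The strong approximation theorem \cite[Th. 7.12]{PR} then says that the elements of reduced norm 1 in $\Q G$ are dense in the corresponding group over the finite adeles. So there is an $x\in(\Q G)^\times$ which lies in $y(\Z_2G)^\times$ and in $(\Z_\ell G)^\times$ for all odd primes $\ell$. Then $u=x^{-1}u_0x$ lies in $\Z_\ell G$ for every prime $\ell$, hence in $\Z G$. It has order 6 and augmentation 1, and it satisfies \eqref{target}. \hfill$\Box$\\

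{\bf Remark:} In the terminology of \cite{Mar}, Theorem 2 gives a strong Sylow theorem for $V(\Z\Sz(q))$ at all odd primes. At the prime 2 our results cover only cyclic subgroups, because the proof of Proposition \ref{local} depends on the periodicity of the cohomology of $\langle u\rangle$. We do not know whether every finite 2-subgroup of $V(\Z\Sz(q))$ is rationally conjugate, or even isomorphic, to a subgroup of $\Sz(q)$.

\end{document}
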